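\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Cv}{\operatorname{Cv}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\epsilon}

\title{Quantum ergodicity without classical ergodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On any closed Riemannian manifold, we show that the limiting statistical distributions of the microlocal lifts of Laplace eigenfunctions are dominated, in the convex order, by the ergodic decomposition of the Liouville measure. This sharpens a theorem of Rivi\`ere. When closed geodesics have measure zero, every dominated distribution occurs after a small compact perturbation of the operator. We then show that the lowest one can occur for a Laplacian with simple spectrum: in every dimension $d\geq 3$, there is a smooth closed manifold which is quantum ergodic although its geodesic flow is not ergodic.
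\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a smooth, closed, connected Riemannian manifold of dimension $d\geq 2$. We write $g^t$ for the geodesic flow on $S^*M$, $L$ for the Liouville probability measure, and $D=\sqrt{-\Delta_g}$. Fix an orthonormal basis $(\psi_j)$ of $L^2(M)$ with
$$D\psi_j=\lambda_j\psi_j,\qquad \lambda_1\leq\lambda_2\leq\cdots.$$
Once a positive quantization $\Op$ is chosen (paragraph~\ref{ss:prelim}), each unit vector $u\in L^2(M)$ defines a probability measure on $S^*M$ by
$$\mu_u(a):=\langle\Op(a)u,u\rangle .$$
We set $\mu_j:=\mu_{\psi_j}$. The basis is \emph{quantum ergodic} if $\mu_j\to L$ along a set of indices of density $1$. This is always the case when $L$ is ergodic~\cite{Sh74,Ze87,CdV85}.

For an arbitrary metric, Rivi\`ere~\cite{Ri13} proved that, along a set of density $1$, the $\mu_j$ accumulate only in the closed convex hull of the ergodic components of $L$. His theorem does not say how the $\mu_j$ are distributed in this convex set, and two classical questions concern that distribution. Percival~\cite{Pe73} and Shnirelman~\cite{Sh93} asked whether eigenfunctions separate according to the ergodic components. The \emph{converse quantum ergodicity problem} asks whether total failure to separate is impossible, that is, whether quantum ergodicity forces $L$ to be ergodic (see Zelditch's appendix to~\cite{MO05}).

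We first strengthen Rivi\`ere's theorem to a statement about the distribution of the $\mu_j$, and we show that the new statement is optimal. We then answer the converse problem in the negative for smooth closed manifolds of every dimension $d\geq3$. Most of the article is devoted to this last result.

\section{Statement of the main results}\label{s:statement}

Let $\mathcal P$ be the compact convex set of probability measures on $S^*M$, with the weak-$\star$ topology, and let $\mathcal M\subset\mathcal P$ be the set of invariant ones. A \emph{Birkhoff set} is a Borel set $\Lambda\subset S^*M$ with $L(\Lambda)=1$ such that
$$L_\rho:=\lim_{T\to+\infty}\frac1T\int_0^T\delta_{g^t\rho}\,dt$$
exists for all $\rho\in\Lambda$. We denote by $\Cv(\Lambda)$ the closed convex hull of $\{L_\rho:\rho\in\Lambda\}$.

A \emph{law} is a Borel probability measure on $\mathcal P$. It is \emph{admissible} if it is carried by $\mathcal M$ and has barycenter $L$. By a monotone class argument, a law $P$ with barycenter $L$ satisfies
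\begin{equation}\label{e:bary}
\int\mu(f)\,dP(\mu)=L(f)\quad\text{for every bounded Borel function $f$ on }S^*M.
\end{equation}
Two admissible laws are the Dirac mass $\delta_L$ and the ergodic decomposition $P_L$, which is the image of $L$ under $\rho\mapsto L_\rho$. They coincide exactly when $L$ is ergodic.

For a bounded interval $J$, set
$$\sharp J:=\sharp\{j:\lambda_j\in J\},\qquad P_J:=\frac1{\sharp J}\sum_{\lambda_j\in J}\delta_{\mu_j}.$$
We call $(J_m)$ a sequence of \emph{Weyl windows} if $\sharp J_m\to\infty$ and the barycenter of $P_{J_m}$ tends to $L$. By the local Weyl law~\cite{DG75,SV97}, as $\lambda\to\infty$, the intervals $[0,\lambda]$ are Weyl windows, and so are $[\lambda,\lambda+w(\lambda)]$ if $w(\lambda)\to\infty$. If the closed geodesics form an $L$-null set, the same holds for $[\lambda,\lambda+\eps)$ with any fixed $\eps>0$, and $\sharp[\lambda,\lambda+\eps)\sim c\,\eps\lambda^{d-1}$.

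\begin{theo}\label{t:order}
Let $P$ be an accumulation point of $(P_{J_m})$ along a sequence of Weyl windows. Then:
\begin{enumerate}
\item $P$ is admissible;
\item for every Birkhoff set $\Lambda$, $P$-almost every $\mu$ satisfies $\mu(\Lambda)=1$ and $\mu=\int_\Lambda L_\rho\,d\mu(\rho)$;
\item for every continuous convex function $\Phi:\mathcal P\to\R$,
$$\Phi(L)\leq\int\Phi\,dP\leq\int_{S^*M}\Phi(L_\rho)\,dL(\rho).$$
\end{enumerate}
\end{theo}

\begin{rema}
Take $J=[0,\lambda]$ and let $\Phi$ be the distance to $\Cv(\Lambda)$. The right-hand side vanishes, and we recover the main theorem of~\cite{Ri13}. The new statement also holds in short windows, needs no closure in (2), and prescribes the mean weight of every component. Its proof is short. It rests on Zelditch's view of quantum ergodicity as a convexity theorem~\cite{Ze06}, and (3) is the maximality of the ergodic decomposition in the Choquet order~\cite{Ph01}.
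\end{rema}

In this language, Percival's prediction reads $P=P_L$ and quantum ergodicity reads $P=\delta_L$. Our second result shows that both ends, and all the admissible laws between them, are compatible with any given aperiodic geodesic flow.

\begin{theo}\label{t:sharp}
Suppose that the closed geodesics form an $L$-null set. For a law $P$, the following are equivalent:
\begin{enumerate}
\item $P$ is admissible;
\item there are a compact selfadjoint operator $K$ and an orthonormal eigenbasis $(e_j)$ of $D+K$, ordered by eigenvalue, such that $\frac1n\sum_{j\leq n}\delta_{\mu_{e_j}}\to P$.
\end{enumerate}
In (2), one can take $\|K\|$ arbitrarily small and $D+K$ with simple spectrum. On the round sphere, every admissible law is obtained as in (2) with $K=0$.
\end{theo}

The case $P=\delta_L$ goes back to the random bases of Zelditch~\cite{Ze92}; see also~\cite{Ma13,CG16}. We use random bases in the second half of our proof. On the sphere, Jakobson and Zelditch~\cite{JZ99} realized every single invariant measure along a subsequence.

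Theorem~\ref{t:sharp} relies either on a nongeometric perturbation or on the freedom to choose a basis in large eigenspaces. One could still hope that a Laplacian with simple spectrum always detects nonergodicity. This is false.

\begin{theo}\label{t:converse}
Let $k\geq1$ and let $N$ be a closed connected hyperbolic manifold of dimension $n\geq2$. On $M=N\times\T^k$ there are smooth metrics, arbitrarily $C^\infty$-close to the product of the hyperbolic metric with a flat one, such that:
\begin{enumerate}
\item $L$ has exactly $2^k$ ergodic components, each of measure $2^{-k}$;
\item the spectrum of $\Delta_g$ is simple;
\item the eigenbasis is quantum ergodic.
\end{enumerate}
If $N$ has no nontrivial isometry, there are also such metrics satisfying (1) and (2) whose isometry group is trivial. For $k=1$, they still satisfy (3).
\end{theo}

Hyperbolic manifolds without nontrivial isometries exist in every dimension~\cite{BL05}. Thus the converse of quantum ergodicity fails in every dimension $d\geq3$, even in the absence of isometries. Taking $k\geq2$, it fails for $d\geq4$ even modulo time reversal. The last part of the theorem, with $k\geq2$, also answers a question from section~3 of~\cite{Ri13}: it gives closed manifolds with finitely many ergodic components which time reversal and isometries do not permute transitively.

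The closest earlier result is that of Gutkin~\cite{Gu09}, who gave a counterexample to the converse among billiard tables. The idea that a symmetry exchanging the components yields quantum ergodicity is his. We know of no earlier counterexample on a smooth closed manifold, where the difficulty is to produce a geodesic flow whose ergodic components can be counted. Ergodic metrics on product manifolds were built by Burns and Gerber~\cite{BG94}. In the direction of Percival's prediction, Galkowski~\cite{Ga14} described semiclassical measures on an ergodic region of a mixed system, Marklof and O'Keefe~\cite{MO05} treated certain quantum maps, and Gomes~\cite{Go18} proved a form of the prediction for almost every mushroom billiard in a one-parameter family.

\begin{rema}
We do not settle the converse problem for closed surfaces. Nor do we decide whether Percival's prediction, corrected for time reversal, holds for a generic metric. By theorem~\ref{t:sharp}, a proof of it would have to use information that is destroyed by compact perturbations of $D$.
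\end{rema}

\subsection*{Organization of the article}
Section~\ref{s:appl} contains two applications of theorem~\ref{t:order}. Theorems~\ref{t:order} and~\ref{t:sharp} are proved in section~\ref{s:proof}. We construct the metrics of theorem~\ref{t:converse} and count their ergodic components in section~\ref{s:dyn}, and we study their spectrum in section~\ref{s:spec}.

\section{Applications of theorem~\ref{t:order}}\label{s:appl}

\subsection{Divided phase space}
The following bound was obtained in~\cite{Ri13} for an ergodic component containing an open ball, up to a null set. That hypothesis can be dropped.

\begin{coro}
Let $\Lambda'$ be an invariant Borel set with $\ell:=L(\Lambda')\in(0,1)$, and suppose that $L':=\ell^{-1}L_{|\Lambda'}$ is ergodic. For every $0<\delta<\ell$, there is a set $S\subset\mathbb N$ of lower density $\geq\delta$ such that every accumulation point $\mu$ of $(\mu_j)_{j\in S}$ satisfies
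$$\mu\geq\frac{\ell-\delta}{1-\delta}\,L'.$$
\end{coro}

\begin{proof}
Put $c=(\ell-\delta)/(1-\delta)$ and $C=\{\mu\in\mathcal P:\mu\geq cL'\}$, a closed set. Let $P$ be an accumulation point of $P_{[0,\lambda]}$. Choose a Birkhoff set $\Lambda$ with $L_\rho=L'$ on $\Lambda\cap\Lambda'$. By theorem~\ref{t:order}(2), $\mu\geq\mu(\Lambda')L'$ for $P$-almost every $\mu$. Hence~\eqref{e:bary} gives $\ell\leq P(C)+c(1-P(C))$, that is, $P(C)\geq\delta$. It follows that $\{j:\dist(\mu_j,C)<1/r\}$ has lower density $\geq\delta$ for every $r$. Take $S=\{j:\dist(\mu_j,C)<1/r(j)\}$, with $r(j)$ increasing slowly enough to infinity.
\end{proof}

\subsection{Entropy}
Let $h_{KS}$ be the Kolmogorov--Sinai entropy and $\chi^+$ the sum of the positive Lyapunov exponents.

\begin{coro}
With $P$ as in theorem~\ref{t:order}, one has $\int h_{KS}\,dP=h_{KS}(L)$, and $P$-almost every $\mu$ satisfies Pesin's formula $h_{KS}(\mu)=\mu(\chi^+)$.
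\end{coro}

\begin{proof}
Entropy is the average of the entropies of the ergodic components: $h_{KS}(\mu)=\int h_{KS}(L_\rho)\,d\mu(\rho)$. So the first claim follows from~\eqref{e:bary}. Ruelle's inequality $h_{KS}(\mu)\leq\mu(\chi^+)$ holds on $\mathcal M$, and it is an equality for $L$ by Pesin's theorem~\cite{BP07}. By~\eqref{e:bary} again, its two sides have the same $P$-integral.
\end{proof}

\section{Proof of theorems~\ref{t:order} and~\ref{t:sharp}}\label{s:proof}

\subsection{Preliminary remarks}\label{ss:prelim}
We use a quantization such that $\Op(1)=\mathrm{Id}$ and $\Op(a)\geq0$ for $a\geq0$; in particular $\|\Op(a)\|\leq\|a\|_\infty$. To get one, start from the Friedrichs quantization $\Op^F$~\cite{CdV85}, let $\Pi_0$ be the projector onto $\ker\Op^F(1)$, put $Q=\Op^F(1)+\Pi_0$, and set $\Op(a)=Q^{-1/2}(\Op^F(a)+L(a)\Pi_0)Q^{-1/2}$. Two quantizations differ by operators of order $-1$, so none of our limits depends on this choice.

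By Egorov's theorem~\cite{Zw12}, if unit vectors $u_m$ tend weakly to $0$ and $\|(D-\tau_m)u_m\|\leq\eps+o(1)$ for some real numbers $\tau_m$, then
\begin{equation}\label{e:egorov}
\limsup_m|\mu_{u_m}(a\circ g^t)-\mu_{u_m}(a)|\leq2\eps|t|\,\|a\|_\infty .
\end{equation}
We metrize $\mathcal P$ by $\dist(\mu,\nu)=\sum_{r\geq1}2^{-r}|\mu(a_r)-\nu(a_r)|$, where the $a_r$ are smooth and dense in the unit ball of $C^0(S^*M,\R)$. The distance to a convex set is then a convex function. Recall also that a bounded nonnegative sequence whose Ces\`aro means tend to $0$ tends to $0$ along a set of density $1$.

\subsection{Proof of theorem~\ref{t:order}}
By~\eqref{e:egorov} with $\eps=0$, we have $\dist(\mu_j,\mathcal M)\to0$. Since $\sharp J_m\to\infty$, the law $P$ is carried by $\mathcal M$. The barycenter depends continuously on the law, and this gives (1).

By~\eqref{e:bary}, $\mu(\Lambda)=1$ for $P$-almost every $\mu$. If such a $\mu$ is invariant, dominated convergence gives, for every continuous $a$,
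$$\mu(a)=\int_\Lambda\frac1T\int_0^Ta(g^t\rho)\,dt\,d\mu(\rho)\longrightarrow\int_\Lambda L_\rho(a)\,d\mu(\rho).$$
This is (2). Jensen's inequality now yields $\Phi(\mu)\leq\int\Phi(L_\rho)\,d\mu(\rho)$. Integrating against $P$ and using~\eqref{e:bary}, we get the upper bound in (3). The lower bound is Jensen's inequality for $P$. \qed

\subsection{Proof of theorem~\ref{t:sharp}}
Assume (2), and let $\lambda'_j$ be the eigenvalue of $e_j$. Since $K$ is compact, $(D-\lambda_j')e_j=-Ke_j\to0$. So $P$ is carried by $\mathcal M$, by~\eqref{e:egorov}. Let $\Pi'$ be the projector onto the span of $e_1,\dots,e_n$, and let $\Pi$ be the spectral projector of $D$ on $[0,\lambda_n+\|K\|+1]$. As $|\lambda_j'-\lambda_j|\leq\|K\|$, we have $\|(1-\Pi)\Pi'\|_{HS}^2=o(n)$. By Weyl's law, $\Pi$ has rank $n+o(n)$. Hence $\Pi-\Pi'$ has trace norm $o(n)$, and $P$ has barycenter $L$.

For the converse, let $P_{\mathcal B}$ denote the empirical law of $(\mu_e)_{e\in\mathcal B}$, for a finite orthonormal family $\mathcal B$. Its barycenter depends only on the span of $\mathcal B$. We first realize $P_L$, then any admissible law.

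\smallskip
\emph{Step 1: separating the components.} Put $\beta(\rho)=\iota(L_\rho)$, where $\iota:\mathcal P\to[0,1]$ is a Borel injection. This function is invariant. Let $X$ generate the geodesic flow and fix $0<\eps<1/2$. Averaging a smooth approximation of $\beta$ over a long time, we find a smooth $b$ with
$$0\leq b\leq1,\qquad\|b-\beta\|_{L^2(L)}\leq\eps,\qquad\|Xb\|_{L^2(L)}\leq\eps^3.$$
Let $B=\Op(b)$ and let $\Pi$ be the spectral projector on $J=[\lambda,\lambda+\eps)$. If $\lambda_j\in J$ is at distance $\geq\eps^2$ from the endpoints, then
$$\|(1-\Pi)B\psi_j\|\leq\eps^{-2}\|[D,B]\psi_j\|.$$
The other eigenvalues of $J$ form a proportion $2\eps+o(1)$ as $\lambda\to\infty$. The mean of $\|[D,B]\psi_j\|^2$ over $J$ tends to $\|Xb\|_{L^2}^2$. Therefore $\|(1-\Pi)B\Pi\|^2_{HS}\leq(3\eps+o(1))\sharp J$.

Let $\mathcal B$ be an orthonormal basis of the range of $\Pi$ which diagonalizes $\Pi B\Pi$. For $e\in\mathcal B$, we have uniformly
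$$\Var_{\mu_e}(b):=\mu_e(b^2)-\mu_e(b)^2=\|Be\|^2-\langle Be,e\rangle^2+o(1)=\|(1-\Pi)Be\|^2+o(1).$$
So every accumulation point $Q_\eps$ of $P_{\mathcal B}$, as $\lambda\to\infty$, has barycenter $L$ and satisfies $\int\Var_\mu(b)\,dQ_\eps\leq3\eps$.

On the laws with barycenter $L$, the functional $Q\mapsto\int\Var_\mu(b)\,dQ$ differs from $Q\mapsto\int\Var_\mu(\beta)\,dQ$ by at most $4\eps$, by~\eqref{e:bary}. In particular the latter is continuous there. Any accumulation point $Q$ of laws $Q_\eps$, as $\eps\to0$, thus satisfies $\int\Var_\mu(\beta)\,dQ=0$, and it is admissible by~\eqref{e:egorov}. For $Q$-almost every $\mu$, the map $\rho\mapsto L_\rho$ is then constant $\mu$-almost everywhere, and its value is $\mu$ because $\mu=\int L_\rho\,d\mu$. Applying~\eqref{e:bary} to $\Phi(L_\rho)$, for all continuous $\Phi$, we get $Q=P_L$.

Letting $\eps$ decrease slowly, we obtain a partition of $[0,\infty)$ into consecutive intervals $J_m$, and orthonormal bases $\mathcal B_m$ of the corresponding spectral subspaces $E_m$, such that
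$$|J_m|\to0,\qquad\sharp J_m\to\infty,\qquad P_{\mathcal B_m}\to P_L.$$
We may take $\sup_m|J_m|$ as small as we wish.

\smallskip
\emph{Step 2: mixing them.} Let $P$ be admissible. Cut $\mathcal M$ into finitely many Borel sets of small diameter and replace $P$ on each by a mass at its barycenter. This approximates $P$ by admissible laws $\sum_ip_i\delta_{\nu_i}$ with $p_i>0$. Let $Q_i$ be the image of $\nu_i\leq L/p_i$ under $\rho\mapsto L_\rho$. Then $P_L=\sum_ip_iQ_i$, and $Q_i$ has barycenter $\nu_i$.

We can split $\mathcal B_m$ into families $\mathcal B_{m,i}$ with relative sizes tending to $p_i$ and with $P_{\mathcal B_{m,i}}\to Q_i$. Indeed, it suffices to cut $\mathcal P$ into small cells with $P_L$-null boundary, to share out the vectors of each cell in the required proportions, and to refine the cells slowly.

If $e$ is a uniformly distributed unit vector in the span of $\mathcal B_{m,i}$, then $\mu_e(a_r)$ has variance at most $1/\sharp\mathcal B_{m,i}$, and its mean tends to $\nu_i(a_r)$. So this span has an orthonormal basis whose empirical law tends to $\delta_{\nu_i}$. The union over $i$ is a basis of $E_m$ whose law tends to $\sum_ip_i\delta_{\nu_i}$. A diagonal argument gives bases $\mathcal B'_m$ of $E_m$ with $P_{\mathcal B'_m}\to P$.

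Define $D+K$ by assigning distinct eigenvalues in $J_m$ to the vectors of $\mathcal B_m'$. Then $K$ preserves each $E_m$, with norm at most $|J_m|$ there, so it is compact and small. Since $\sharp J_m=o(\sum_{m'<m}\sharp J_{m'})$, assertion (2) follows.

On the round sphere, we take the eigenspaces for the $E_m$. They are Weyl windows because the isometries act transitively on $S^*M$. Consecutive distinct eigenvalues of $D$ differ by at least $1$, so $\|(1-\Pi)B\psi_j\|\leq\|[D,B]\psi_j\|$. Both steps apply, and they produce eigenfunctions of $D$. \qed

\section{Geodesic flows with $2^k$ ergodic components}\label{s:dyn}

Our metrics can be written in two ways. The first exhibits invariant hypersurfaces which cut $S^*M$ into $2^k$ pieces. The second shows that the flow is partially hyperbolic in a suitable norm, uniformly up to the directions tangent to the torus. Ergodicity of each piece then comes from Hopf's argument, as in~\cite{BP74}, combined with scattering maps along homoclinic orbits, in the sense of~\cite{DLS08}.

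\subsection{The family of metrics}\label{ss:family}
Let $g_0$ be the hyperbolic metric on $N$ and $G^t$ its geodesic flow. Let $\T=\prod_{i=1}^k\R/\ell_i\mathbb Z$, where the numbers $\omega_i=2\pi/\ell_i\leq1$ have rationally independent squares. Points of $M=N\times\T$ are written $(y,x)$, and $g_*=g_0+\sum dx_i^2$.

Choose primitive closed geodesics $\gamma,\gamma'$ of $N$ with different images, a geodesic $\sigma$ heteroclinic from $\gamma$ to $\gamma'$, and a geodesic $\sigma'$ heteroclinic from $\gamma'$ to $\gamma$. By shadowing, there are geodesics $\sigma_m$, $m\geq2$, homoclinic to $\gamma$, which follow $\sigma$, turn more and more often around $\gamma'$, and return along $\sigma'$. We may assume that their images are distinct. Their closures converge, in the Hausdorff sense, to $Z=\gamma\cup\gamma'\cup\sigma\cup\sigma'$.

Two geodesics with different images meet in a countable set. So we can pick $y_\infty\in\sigma$ outside $\gamma\cup\bigcup_m\sigma_m$, and simple points $y_m$ of $\sigma_m$, with $y_m\to y_\infty$, lying outside the compact set $Z\cup\bigcup_{m'\neq m}\sigma_{m'}$. Take pairwise disjoint closed balls $B_m$ centered at $y_m$, of radius $r_m\leq m^{-2}$, such that the concentric ball of radius $3r_m$ misses this compact set and is crossed only once by $\sigma_m$. Take also disjoint closed balls $B_0',\dots,B_k'$ away from $Z$, the $\sigma_m$ and the $B_m$. The union $\mathcal O$ of all these balls and $\{y_\infty\}$ is compact. It misses a neighborhood $U$ of $\gamma$, and $\overline{\sigma_m}$ meets it only in $B_m$.

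We say that $B_m$ has \emph{type} $i\in\{1,\dots,k\}$ if $m\equiv i \pmod k$. Fix smooth functions $\chi_m\geq0$ supported in $B_m$ with $\chi_m(y_m)>0$, and arbitrary real numbers $c_m$. Our parameter is $e=((\eps_m),h,w_1,\dots,w_k)$, where:
\begin{itemize}
\item $|\eps_m|\leq\bar\eps_m$, the numbers $\bar\eps_m>0$ being small and rapidly decreasing;
\item $h$ is a small smooth symmetric $2$-tensor on $N$ supported in $B_0'$;
\item $w_i(y,x_i)$ is a small smooth function, odd in $x_i$ and supported over $B_i'$.
\end{itemize}
Here $h$ and $w_i$ range over convex open neighborhoods of $0$ in the $C^\infty$ topology. The parameters form a convex Baire space $\mathcal E$. We set
\begin{equation}\label{e:metric}
\begin{gathered}
u_i(y,x_i)=w_i(y,x_i)+\sum_{m\equiv i}\eps_m\chi_m(y)\frac{\sin\omega_i(x_i-c_m)}{\omega_i},\\
f_i=\frac{1+\partial_{x_i}u_i}{\sqrt{1-|d_yu_i|_{g_0}^2}},\qquad g=g_0+h+\sum_{i=1}^kf_i^2\,dx_i^2 .
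\end{gathered}
\end{equation}
If the $\bar\eps_m$ decrease fast enough, $g$ is smooth and depends continuously on $e$. By shrinking $\mathcal E$, we can keep the $u_i$ and $h$ in any given $C^\infty$-neighborhood of $0$.

Let $p_i$ be the momentum dual to $x_i$. Hamilton's equations for $H=\frac12|\cdot|_g^2$ give
\begin{equation}\label{e:barrier}
\dot p_i=p_i^2f_i^{-3}\partial_{x_i}f_i .
\end{equation}
Hence the $2^k$ open sets $\Omega_\varsigma=\{\varsigma_ip_i>0\text{ for all }i\}\subset S^*M$, $\varsigma\in\{\pm1\}^k$, are invariant. Each has measure $2^{-k}$, since $H$ is even in every $p_i$.

\begin{prop}\label{p:erg}
If $\mathcal E$ is small enough and $\eps_m\neq0$ for all $m$, then the flow is ergodic on each $\Omega_\varsigma$.
\end{prop}

The rest of this section proves this proposition. We begin with the second expression of the metric.

\begin{lemm}\label{l:normal}
There is a diffeomorphism $\Theta$ of $N\times\T$, equal to the identity outside $\mathcal O\times\T$, such that $\Theta^*g=g_s+\sum ds_i^2$, where $(g_s)_{s\in\T}$ is a smooth family of metrics on $N$. This family tends to $g_0$ in $C^\infty$ as the $u_i$ and $h$ tend to $0$.
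\end{lemm}

\begin{proof}
Let $S_i=x_i+u_i$, with values in $\R/\ell_i\mathbb Z$. The definition of $f_i$ says that $|dS_i|_g=1$. As the $u_i$ live over disjoint balls, the fields $\nabla S_i$ are orthonormal and commute.

We claim that the flow $\theta_i^t$ of $\nabla S_i$ is $\ell_i$-periodic. Where $u_i$ vanishes to first order, $\nabla S_i=\partial_{x_i}$. Any other orbit stays over one ball, on which $u_i$ is odd about some value $x_i=c$. The reflection $R:x_i\mapsto2c-x_i$ is an isometry over this ball and reverses $\nabla S_i$. It fixes $\{S_i=c\}$ and $\{S_i=c+\ell_i/2\}$ pointwise. So, if $S_i(z)=c$,
$$\theta_i^{\ell_i/2}z=R\,\theta_i^{\ell_i/2}z=\theta_i^{-\ell_i/2}z,$$
which proves the claim.

We thus have an action $\theta^s$ of $\T$ with $S\circ\theta^s=S+s$. The fiber $S^{-1}(0)$ is the graph of a small map $x^0:N\to\T$. Set $\Theta(y,s)=\theta^s(y,x^0(y))$. The fields $\partial_{s_i}$ correspond to the $\nabla S_i$, which are orthonormal and orthogonal to the fibers of $S$.
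\end{proof}

\subsection{Stable and unstable foliations}
We work in the coordinates of lemma~\ref{l:normal}, which agree with the original ones outside $\mathcal O\times\T$. Write a covector as $(Iv,s,p)$, with $v\in S^*N$ unitary for $g_0$, $I\geq0$, and $p$ dual to $s$. The set $\{I>0\}$ has full measure and is identified with
$$\mathcal X=S^*N\times\T\times\HH^{k+1},\qquad \HH^{k+1}=\{(I,p):I>0\}.$$
We give $\mathcal X$ the product of the Sasaki metric, the flat metric, and the hyperbolic metric $(dI^2+dp^2)/I^2$. It has bounded geometry.

We have $2H=|p|^2+I^2(1+b(v,s))$, with $b$ small in $C^4$. By homogeneity, the Hamiltonian flow $\varphi^t$ of $H$ is given by
\begin{equation}\label{e:ham}
\dot v=I\big(X_0(v)+Z_1(v,s)\big),\qquad\dot I=I^2Z_2(v,s),\qquad\dot s=p,\qquad\dot p=I^2Z_3(v,s),
\end{equation}
where $X_0$ generates $G^t$ and the $Z_i$ are small in $C^3$. In particular $\mathcal X$ is invariant.

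For $b=0$, the flow is $\varphi_0^t(v,s,I,p)=(G^{It}v,s+pt,I,p)$. It preserves the horospherical foliations $\mathcal W_0^s,\mathcal W_0^u$ coming from $S^*N$, with tangent bundles $E_0^s,E_0^u$, and the orthogonal complement $E_0^c$ of $E_0^s\oplus E_0^u$. At a point with $I=I_0$, the differential of $\varphi_0^{1/I_0}$ multiplies lengths by $e^{-1}$ on $E_0^s$, by $e$ on $E_0^u$, and by a factor in $[1/2,2]$ on $E_0^c$.

\begin{lemm}\label{l:fol}
If $\mathcal E$ is small enough, $\mathcal X$ carries two continuous foliations $\mathcal W^s,\mathcal W^u$, with complete $C^1$ leaves of dimension $n-1$, such that:
\begin{enumerate}
\item two orbits issued from a leaf of $\mathcal W^s$ (resp.\ $\mathcal W^u$) are asymptotic as $t\to+\infty$ (resp.\ $-\infty$);
\item the leaves are tangent to cones around $E_0^s$ (resp.\ $E_0^u$) of uniform aperture, which can be made as small as we wish by shrinking $\mathcal E$;
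\item let $(w,\beta)$, $\beta\in\R^{n-1}$, be smooth local coordinates such that $\{\beta=0\}$ is transverse to one of the foliations, and let $\pi$ be the local projection onto $\{\beta=0\}$ along its leaves. Near any point of $\{\beta=0\}$, one has $|\pi(w,\beta)-w|\leq C|\beta|$, and $(w,\beta)\mapsto(\pi(w,\beta),\beta)$ is a homeomorphism which changes the Lebesgue measure of Borel sets by at most a bounded factor.
\end{enumerate}
\end{lemm}

\begin{proof}
We treat $\mathcal W^s$; the other case is symmetric.

\emph{Uniformity.} Fix $z_0=(v_0,s_0,I_0,p_0)$ and substitute
$$t=t'/I_0,\qquad I=I_0I',\qquad p=p_0+I_0p',\qquad s=s'+p_0t.$$
For each $t$, this is an isometry of $\mathcal X$. It leaves~\eqref{e:ham} unchanged, except that the $Z_i$ are evaluated at $(v,s'+p_0t)$, which does not affect their $C^3$ norms in the space variables. The point $z_0$ now lies in the fixed compact set $\{I'=1,\ p'=0\}$. Hence, for $|t'|\leq1$, the maps $\varphi^{t'/I_0}$ and $\varphi_0^{t'/I_0}$ are $C^3$-bounded and $C^3$-close on the unit ball around $z_0$, uniformly in $z_0$.

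\emph{Leaves.} Given $z$, put $t_0=0$, $z_l=\varphi^{t_l}z$ and $t_{l+1}=t_l+1/I(z_l)$. As $I$ is bounded along the orbit, $t_l\to\infty$. In exponential charts of a small fixed radius at the $z_l$, the maps $\varphi^{t_{l+1}-t_l}$ are uniformly $C^1$-close to linear maps with the rates listed above. Since $e^{-1}<1/2$, the Hadamard--Perron theorem for sequences of maps~\cite[Theorem 6.2.8]{KH95} gives a strong stable disc of fixed size through $z$, almost tangent to $E_0^s$. This disc is the limit, at a rate depending only on $l$, of the $l$-fold graph transforms of discs through $z_l$ almost tangent to $E_0^s$. Since $2e^{-2}<1$, the graph transform preserves a uniform $C^2$ bound, so the convergence is $C^1$ for initial discs of bounded curvature.

Let $\tau_z(t)=\int_0^tI(\varphi^rz)\,dr$. It increases by nearly $1$ between $t_l$ and $t_{l+1}$, and it tends to infinity locally uniformly in $z$. As $e^{-1}<e^{-3/4}<1/2$, the union of the preimages of the stable discs of the $z_l$ is
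$$\mathcal W^s(z)=\big\{z':\ \dist(\varphi^tz,\varphi^tz')=O(e^{-3\tau_z(t)/4})\text{ as }t\to+\infty\big\}.$$
For $z'$ in this set, $\tau_z-\tau_{z'}$ is bounded, because $\log I$ is Lipschitz. So these sets partition $\mathcal X$, and (1) and (2) hold.

\emph{Absolute continuity.} Consider the smooth foliations $\mathcal F_t=\varphi^{-t}\mathcal W_0^s$. By the above, their plaques are uniformly $C^2$ and converge in $C^1$, locally uniformly, to those of $\mathcal W^s$. The symplectic volume is preserved by $\varphi^t$, and its conditional measures on $\mathcal W_0^s$ are proportional to the Riemannian volume of the leaves. Its conditional densities on the plaques of $\mathcal F_t$ are therefore proportional to the Jacobian of $\varphi^t$ along these plaques. The ratio of this Jacobian at two points $z,z'$ of a plaque is at most
$$\exp\Big(C\sum_{t_l\leq t}\dist(\varphi^{t_l}z,\varphi^{t_l}z')\Big)\leq C'.$$

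In the coordinates of (3), and for large $t$, the plaques of $\mathcal F_t$ are graphs $\beta\mapsto(\Xi_t(w,\beta),\beta)$ of bounded slope, with $\Xi_t(w,0)=w$. Up to bounded factors, the conditional density on such a plaque is proportional to $\det\partial_w\Xi_t(w,\beta)$, which equals $1$ at $\beta=0$. So this determinant lies in $[C^{-1},C]$, uniformly in $t$. The maps $(w,\beta)\mapsto(\Xi_t(w,\beta),\beta)$ converge uniformly to a continuous map, which is injective because distinct leaves are disjoint. It is thus a homeomorphism onto an open set, and it inherits the two-sided bound on measures. Its inverse is the map in (3).
\end{proof}

We record a consequence of (3). If $A$ is a bounded Borel function which is constant on the leaves, then
\begin{equation}\label{e:trace}
A(w,\delta\beta)\longrightarrow A(w,0)\quad\text{in }L^1_{\mathrm{loc}}(dw\,d\beta),\quad\text{as }\delta\to0.
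\end{equation}
This is clear if $A(\cdot,0)$ is continuous. The general case follows by approximation, since (3) gives $\iint|F(\pi(w,\delta\beta))|\,dw\,d\beta\leq C\|F\|_{L^1}$ uniformly in $\delta$.

\subsection{Reduction to a function of the momenta}
Let $A$ be a bounded measurable invariant function on $S^*M$, extended to $\mathcal X$ so as to be homogeneous of degree $0$. By Hopf's argument, $A$ agrees almost everywhere with bounded Borel functions $A^s$ and $A^u$ which are flow invariant and constant on the leaves of $\mathcal W^s$ and $\mathcal W^u$ respectively. To obtain them, approximate $A$ quickly in $L^1(L)$ by uniformly bounded continuous functions. The upper forward (resp.\ backward) Birkhoff averages of these are constant on the leaves by lemma~\ref{l:fol}(1), and we take their upper limit.

Near the lift of $\gamma$ to $S^*N$, the stable and unstable horospherical subgroups give smooth coordinates $(\theta,\alpha,\beta)\in\R\times\R^{n-1}\times\R^{n-1}$ in which
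$$G^t(\theta,\alpha,\beta)=(\theta+t,e^{-t}\alpha,e^t\beta).$$
Here $\theta$ is taken modulo the length of $\gamma$, with an orthogonal identification of the variables $\alpha$ and $\beta$. Fix $\delta_0$ so small that $\{|\alpha|,|\beta|<\delta_0\}$ lies over $U$. There $\varphi^t=\varphi_0^t$. Put $\zeta=(\theta,s,I,p)$ and
$$W_\gamma^+=\{\beta=0,\ |\alpha|<\delta_0\},\qquad W_\gamma^-=\{\alpha=0,\ |\beta|<\delta_0\}.$$
These submanifolds of $\mathcal X$ are tangent to $E_0^c\oplus E_0^s$ and $E_0^c\oplus E_0^u$. So they are transverse to $\mathcal W^u$ and $\mathcal W^s$ respectively.

\begin{lemm}\label{l:F}
There is a bounded function $F(I,p)$, homogeneous of degree $0$, such that $A^u=F$ almost everywhere on $W_\gamma^+$ and $A^s=F$ almost everywhere on $W_\gamma^-$. If $\mathcal E$ is small enough, the linear map $A\mapsto F$ is injective.
\end{lemm}

\begin{proof}
Let $A^+(\zeta,\alpha)$ and $A^-(\zeta,\beta)$ be the two restrictions. By~\eqref{e:trace}, they are homogeneous and depend linearly on $A$. The map $T_r\zeta=(\theta+r,s+rp/I,I,p)$ preserves Lebesgue measure. Flowing for a time $r/I$, we get
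$$A(\zeta,\alpha,e^{-r}\beta)=A(T_r\zeta,e^{-r}\alpha,\beta)\quad\text{almost everywhere.}$$
Restrict $(I,p)$ to a compact set and apply~\eqref{e:trace} to both sides. This gives
\begin{equation}\label{e:match}
\|A^+(\zeta,\alpha)-A^-(T_r\zeta,\beta)\|_{L^1(d\zeta\,d\alpha\,d\beta)}\to0\quad\text{as }r\to+\infty.
\end{equation}
Thus $A^+$ is a limit of functions which do not depend on $\alpha$, so it does not depend on $\alpha$. Likewise $A^-$ does not depend on $\beta$. By flow invariance, both are invariant under the linear flow $T_r$ in $(\theta,s)$, which is ergodic for almost every $(I,p)$. So both are functions of $(I,p)$, and they coincide by~\eqref{e:match}.

The weak stable manifold of $\gamma$ is dense in $S^*N$. By compactness, a compact piece of it crosses every unstable disc of radius $1$. Flowing forward, we find $R$ such that every unstable disc of radius $R$ crosses $\{\beta=0,\ |\alpha|<\delta_0/2\}$. By lemma~\ref{l:fol}(2) and the smoothness of $E_0^u$, the discs of radius $R+1$ in $\mathcal W^u$ are uniformly $C^1$-close to those in $\mathcal W_0^u$ when $\mathcal E$ is small. Hence every leaf of $\mathcal W^u$ meets $W_\gamma^+$.

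Suppose now that $F=0$, and consider the set of points near which $A^u$ vanishes almost everywhere. By lemma~\ref{l:fol}(3), it contains $W_\gamma^+$ and is a union of leaves of $\mathcal W^u$. It is therefore all of $\mathcal X$.
\end{proof}

\subsection{Proof of proposition~\ref{p:erg}}
We show that $F$ is constant on each of the $2^k$ connected components of $\{(I,p)\in\HH^{k+1}:p_1\cdots p_k\neq0\}$. By lemma~\ref{l:F}, the bounded invariant functions then form a space of dimension at most $2^k$. This space contains the indicator functions of the $\Omega_\varsigma$, and the proposition follows.

Let $K_m=\{1/m\leq I,|p_1|,\dots,|p_k|\leq m\}$. Fix $m$ and let $i$ be the type of $B_m$. Parametrize $\sigma_m$ by arclength with $\sigma_m(0)=y_m$, and let $v^\pm\in S^*N$ be its directions at times $\pm2r_m$. The forward geodesic of $v^+$ and the backward geodesic of $v^-$ stay at a positive distance from $\mathcal O$. The same is then true for a small piece $V^+$ of the weak stable manifold of $v^+$, and for a small piece $V^-$ of the weak unstable manifold of $v^-$.

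Let $W^+=V^+\times\T\times\HH^{k+1}$, and let $q^+=(I,p)$ on $W^+$. Let $W^-$ be the image of $V^-\times\T\times\HH^{k+1}$ under $z\mapsto\varphi^{4r_m/I(z)}z$, and let $q^-$ be the function on $W^-$ giving the value of $(I,p)$ at the initial point $z$. We only consider $(I,p)$ near $K_m$ and small $\eps_m$. The orbits involved then meet no ball other than $B_m$, so \emph{these objects depend only on $\eps_m$}, and they do so smoothly. By lemma~\ref{l:F} and flow invariance,
$$A^u=F\circ q^+\ \text{a.e. on }W^+,\qquad A^s=F\circ q^-\ \text{a.e. on }W^-.$$

For $\eps_m=0$, the manifolds $W^+$ and $W^-$ meet transversally along the product of an arc of the lift of $\sigma_m$ with $\T\times\HH^{k+1}$, and $q^+=q^-$ there. For small $\eps_m$, they meet transversally along a nearby manifold $\mathcal H$, on which $q^+$ and $q^-$ are submersions. They also remain transverse to $\mathcal W^u$ and $\mathcal W^s$ respectively. We claim that
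\begin{equation}\label{e:scatt}
F\circ q^+=F\circ q^-\quad\text{almost everywhere on }\mathcal H.
\end{equation}
Take local coordinates $(\zeta,\alpha,\beta)$ with $W^+=\{\beta=0\}$ and $W^-=\{\alpha=0\}$. Let $\mathfrak m_\delta$ be the normalized Lebesgue measure on the tube $\{|\alpha|,|\beta|<\delta\}$, and let $\pi^u$ be the projection onto $W^+$ along $\mathcal W^u$. Then $A=F\circ q^+\circ\pi^u$ almost everywhere. By lemma~\ref{l:fol}(3), $\pi^u_*\mathfrak m_\delta$ is at most a constant times the normalized Lebesgue measure on $\{|\alpha|<C\delta\}\subset W^+$. As $q^+$ is a submersion in $\zeta$, the image of $\mathfrak m_\delta$ under $q^+\circ\pi^u$ has a density bounded independently of $\delta$. Approximating $F$ in $L^1$ by continuous functions, we obtain
$$\int|A-F(q^+(\zeta,0,0))|\,d\mathfrak m_\delta\to0\quad\text{as }\delta\to0.$$
The same holds with $q^-$, and~\eqref{e:scatt} follows.

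It remains to compare $q^+$ and $q^-$. Parametrize $\mathcal H$ by the position along $\sigma_m$, by $q^-=(I,p)$, and by the coordinate $x\in\T$ at which the corresponding unperturbed orbit passes over $y_m$. Crossing $B_m$ preserves the energy and the momenta $p_{i'}$ with $i'\neq i$. So $q^+$ differs from $q^-$ only by a change of the polar angle $\vartheta_i$ in the $(I,p_i)$-plane. Over $B_m$ we have $f_i=1+\eps_m\chi_m\cos\omega_i(x_i-c_m)+O(\eps_m^2)$. Integrating~\eqref{e:barrier}, we find
$$p_i^+-p_i=-\eps_m\frac{\omega_ip_i^2}{I}\int\chi_m(\sigma_m(r))\sin\omega_i\Big(x_i-c_m+\frac{rp_i}{I}\Big)dr+O(\eps_m^2),$$
where the remainder is estimated in $C^1$. On $K_m$ and on the support of the integrand, $|\omega_irp_i/I|\leq1$. The $x_i$-derivative of the integral at $x_i=c_m$ is therefore positive. We fix $\bar\eps_m$ so small that, for $0<|\eps_m|\leq\bar\eps_m$:
\begin{itemize}
\item $\partial_{x_i}\vartheta_i^+\neq0$ on the part of $\mathcal H$ where $x_i=c_m$ and $q^-\in K_m$;
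\item the image of this part under $q^+$ contains $K_{m-1}$.
\end{itemize}
The right-hand side of~\eqref{e:scatt} does not depend on $x_i$. Differentiating in the sense of distributions, we get $\big((\partial_{\vartheta_i}F)\circ q^+\big)\,\partial_{x_i}\vartheta_i^+=0$. As $q^+$ is a submersion, $\partial_{\vartheta_i}F=0$ near $K_{m-1}$.

There are infinitely many balls of each type. So, on $\{p_1\cdots p_k\neq0\}$, the function $F$ is annihilated by all the fields $I\partial_{p_i}-p_i\partial_I$. It is also annihilated by the radial field. These $k+1$ fields span the tangent space when $I>0$, so $F$ is locally constant there. \qed

\section{The spectrum, and proof of theorem~\ref{t:converse}}\label{s:spec}

\subsection{Generic simplicity}
Generic metrics have simple spectrum~\cite{Uh76}, but we need this within the very special family $\mathcal E$. We use the method of analytic paths, as in~\cite{HJ09}, which reduces the question to a computation near $g_*$. In this section, eigenvalues are those of $-\Delta$.

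\begin{lemm}\label{l:split}
For every $E_0$, there is $e\in\mathcal E$ for which all eigenvalues $\leq E_0$ are simple.
\end{lemm}

\begin{proof}
We take all $\eps_m=0$. For $w=0$, the eigenvalues are $\kappa_l+|\nu|^2$, where $\nu_i\in\omega_i\mathbb Z_{\geq0}$ and $(\kappa_l,\phi_l)_{l\geq0}$ are the real normalized eigenpairs of $(N,g_0+h)$. Only finitely many labels $(l,\nu)$ matter, namely those with eigenvalue $\leq E_0+1$.

\emph{Choice of $h$.} Let $\phi,\phi'$ be real orthonormal eigenfunctions on $N$, with eigenvalues $\kappa,\kappa'$ and with $\phi$ nonconstant. The trace-free parts of $d\phi\otimes d\phi$ and $d\phi'\otimes d\phi'$ cannot agree on $B_0'$. Otherwise $d\phi=\pm d\phi'$ pointwise, so $\phi=\pm\phi'+c$ on a small ball where $d\phi\neq0$. Applying the Laplacian gives $\kappa\phi=\kappa'(\phi-c)$, so $\kappa=\kappa'$ and $c=0$. This contradicts unique continuation.

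For a trace-free variation $\dot h$, the first variation of the eigenvalues is given by the form $-\int\dot h(\nabla\phi,\nabla\phi)$. So variations supported in $B_0'$ split any multiple eigenvalue, and they change any difference of two simple eigenvalues. As the $\omega_i^2$ are rationally independent, we can choose an arbitrarily small $h$ such that distinct relevant labels give distinct numbers $\kappa_l+|\nu|^2$.

For $h=0$, no nonconstant eigenfunction $\phi$ has $\Delta(\phi^2)=0$ on an open set: by analyticity, $\phi^2$ would be harmonic on $N$, hence constant. By compactness, for small $h$ we still have $\Delta(\phi_l^2)\not\equiv0$ on $B_i'$, for all $i\geq1$ and all relevant $l\neq0$.

\emph{Choice of $w$.} The eigenspace with label $(l,\nu)$ is spanned by the products of $\phi_l$ with one factor $\cos\nu_ix_i$ or $\sin\nu_ix_i$ for each $i$ such that $\nu_i\neq0$. These products have different parities under the reflections $x_i\mapsto-x_i$, which remain isometries for all $w$. Each eigenvalue is simple in its parity class, so it continues analytically in $w$. It suffices to show that no two of these branches are identical. Indeed, a generic small $w$ in a suitable finite-dimensional space then separates all of them.

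Two branches differ in some factor $i$, and we vary only $w_i$. The other circles then split off. Dropping the index $i$, we must separate the branches $E_{\cos}$ and $E_{\sin}$ issued from $\psi=\phi_l\cos\nu x$ and $\psi=\phi_l\sin\nu x$, where $\nu>0$ and $E=\kappa_l+\nu^2$. The eigenvalue equation is given by the form
$$\iint\big(f|\nabla_y\psi|^2+f^{-1}(\partial_x\psi)^2-Ef\psi^2\big)\,dy\,dx,$$
whose first variation at $f=1$ is
\begin{equation}\label{e:firstvar}
\iint\dot f\,\big(|\nabla_y\psi|^2-(\partial_x\psi)^2-E\psi^2\big)\,dy\,dx.
\end{equation}

If $l\neq0$, take $w=t\chi(y)\sin(2\nu x)/(2\nu)$, so that $\dot f=\chi\cos2\nu x$. Then~\eqref{e:firstvar} gives
$$\dot E_{\cos}=-\dot E_{\sin}=\frac14\int_N\chi\,\Delta(\phi_l^2),$$
which is nonzero for a suitable $\chi$ supported in $B_i'$.

If $l=0$, take $w=(t_1\eta_1(y)+t_2\eta_2(y))\sin(\nu x)/\nu$, where $\eta_1,\eta_2$ have disjoint supports in $B_i'$. We use $\psi=\cos\nu x$ and $\psi=\sin\nu x$. The first derivatives of the eigenvalues vanish, and the form has no term in $t_1t_2$. Second order perturbation theory gives
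$$\|\psi\|^2\,\partial_{t_1}\partial_{t_2}E=-2\langle(-\Delta-E)^{-1}\varrho_1,\varrho_2\rangle,\qquad\varrho_a=\partial_x(\dot f_a\,\partial_x\psi)-\nu^2\dot f_a\psi,$$
where $\dot f_a=\eta_a\cos\nu x$ and the inverse is the reduced resolvent. Explicitly,
$$\varrho_a=-\tfrac{\nu^2}2\eta_a(1+3\cos2\nu x)\ \text{ for the cosine},\qquad\varrho_a=-\tfrac{3\nu^2}2\eta_a\sin2\nu x\ \text{ for the sine}.$$
The terms of frequency $2\nu$ contribute equally to both branches. Hence
$$\partial_{t_1}\partial_{t_2}(E_{\cos}-E_{\sin})=-\frac{\nu^4}{\operatorname{vol}N}\big\langle(-\Delta_N-\nu^2)^{-1}\eta_1,\eta_2\big\rangle .$$
This resolvent exists by the choice of $h$, and its kernel is positive near the diagonal. So the right-hand side is nonzero if $\eta_1,\eta_2\geq0$ are nonzero and supported near a common point.
\end{proof}

\begin{prop}\label{p:simple}
The spectrum is simple for a residual set of $e\in\mathcal E$.
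\end{prop}

\begin{proof}
For each $E_1$, the set of parameters whose eigenvalues $\leq E_1$ are simple is open. We show that it is dense. Along a segment $(e_t)_{0\leq t\leq1}$ in $\mathcal E$, the metric is analytic in $t$, so the eigenvalues form analytic branches~\cite[Chapter VII]{Ka76}. The nonzero ones satisfy $|\partial_t\log E|\leq C$, with $C$ uniform on $\mathcal E$. Let $e_1$ be arbitrary, and let $e_0$ be given by lemma~\ref{l:split} with $E_0=\exp(C)E_1$. The branches which take a value $\leq E_1$ start in $[0,E_0]$. They are finite in number and distinct at $t=0$, so they meet for only finitely many $t$. Hence there are good parameters arbitrarily close to $e_1$.
\end{proof}

\subsection{Proof of theorem~\ref{t:converse}}
The condition that all $\eps_m$ be nonzero is residual. By propositions~\ref{p:erg} and~\ref{p:simple}, assertions (1) and (2) hold on a dense subset $\mathcal E'$ of $\mathcal E$, whatever the numbers $c_m$. The ergodic components are the measures $L_\varsigma=2^kL_{|\Omega_\varsigma}$. By theorem~\ref{t:order}, any accumulation point $P$ of $P_{[0,\lambda]}$ is carried by the convex combinations of the $L_\varsigma$.

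Take first all $c_m=0$. Each reflection $x_i\mapsto-x_i$ is an isometry, and it maps $\psi_j$ to $\pm\psi_j$ because the spectrum is simple. Every accumulation point of $(\mu_j)$ is thus invariant under these reflections. They permute the $L_\varsigma$ transitively, so the only invariant convex combination is $L$. Hence $P=\delta_L$, the Ces\`aro means of $\dist(\mu_j,L)$ tend to $0$, and (3) follows.

For $k=1$, no reflection is needed. Simplicity makes $\overline{\psi_j}$ proportional to $\psi_j$, so the accumulation points of $(\mu_j)$ are invariant under time reversal, which exchanges the two components. Thus (3) holds on $\mathcal E'$ for any choice of the $c_m$.

Finally, suppose that $N$ has no nontrivial isometry. The isometries of $g_*$ are then products of isometries of the $k$ circles. Choose the $c_m$ so that, for each $i$, two balls of type $i$ satisfy $\omega_i(c_m-c_{m'})\notin\pi\mathbb Z$. For small $t>0$, pick a metric $\tilde g_t$ from $\mathcal E'$ within $t^2$, in the $C^2$ norm, of the metric with parameter $((t\bar\eps_m),0,0)$. The scalar curvature of $g_0+f^2dx^2$ is $\operatorname{Scal}(g_0)-2f^{-1}\Delta_yf$. Therefore, uniformly on $M$,
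$$\frac{\operatorname{Scal}(\tilde g_t)-\operatorname{Scal}(g_*)}t\longrightarrow\Psi:=-2\sum_{i=1}^k\sum_{m\equiv i}\bar\eps_m\,\Delta\chi_m(y)\cos\omega_i(x_i-c_m).$$
By the choice of the $c_m$, no nontrivial isometry of $g_*$ preserves $\Psi$.

Assume that $\tilde g_t$ has a nontrivial isometry group along a sequence $t\to0$. By Newman's theorem~\cite[Section III.9]{Br72}, a nontrivial action of a compact Lie group on $M$ has an orbit of diameter at least a fixed positive constant. So we can find isometries of the $\tilde g_t$ which stay away from the identity. A subsequence converges uniformly to a nontrivial isometry of $g_*$. Since $\operatorname{Scal}(g_*)$ is constant, this isometry preserves $\Psi$, a contradiction. Hence $\tilde g_t$ has trivial isometry group for all small $t$. \qed

\end{document}
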